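\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\sH{\mathscr{H}}
\def\bd{\mathbf{d}}
\DeclareMathOperator{\rat}{rat}

\title{Lyapunov exponents of rational maps at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sublevel sets of the Lyapunov exponent are compact in the
moduli space of complex rational maps of degree $d\ge4$. The threshold is
$\sum\frac{d_j}{d}\log d_j$, where $(d_j)$ is the partition of $d$ into
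$\lfloor\sqrt d\rfloor$ parts that are as equal as possible. Every larger
number is the limit of the exponent along some degenerating sequence, whereas
meromorphic families produce only finitely many limits, which we list. The
threshold is also approached by postcritically finite maps with uniformly
bounded multipliers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an integer $d\ge 2$. The conjugacy classes of complex rational maps of
degree $d$ form a normal irreducible affine variety $\rat_d(\C)$ of dimension
$2d-2$. A sequence $(f_n)$ \emph{degenerates} when the classes $[f_n]$ tend to
infinity in this variety.

Let $\mu_f$ be the measure of maximal entropy of a map $f$ of degree $d$. The
\emph{Lyapunov exponent} of $f$ is
\[
\chi_f=\int\log\|Df\|\,d\mu_f ,
\]
where the norm is taken in any continuous conformal metric on $\P^1(\C)$. It
depends continuously on $[f]$, and the Hausdorff dimension of $\mu_f$ equals
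$\log d/\chi_f$, see~\cite{Man88}. It is plurisubharmonic in holomorphic
families, and pluriharmonic in stable ones~\cite{DeM03}. One has
$\chi_f\ge\frac12\log d$, with equality exactly for Latt\`es
maps~\cite{Zdu90}. We shall also consider the maximal growth rate of the
multipliers,
\[
\chi^{\max}_f=\sup\Bigl\{\tfrac1l\log|(f^l)'(p)| \;:\; l\ge1,\ f^l(p)=p\Bigr\}.
\]
Since $\chi_f$ is a limit of averages over repelling cycles~\cite{BDM08}, we
have $\chi_f\le\chi_f^{\max}$.

\medskip

We are interested in the properness problem for these two functions: which
bounds on $\chi_f$, or on $\chi_f^{\max}$, confine $[f]$ to a compact set?

In some situations any bound does. For polynomials this goes back to Branner
and Hubbard~\cite{BH88}. In degrees $2$ and $3$, degeneration forces
multipliers to blow up by results of Milnor~\cite{Mil93} and
Favre~\cite{Fav25}, and the properness of $\chi$ follows
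from~\cite{FG25,FRL25}.

Properness fails in every degree $d\ge4$. The classical counterexamples are
the flexible Latt\`es maps and McMullen's maps $z^p+t/z^q$ with $1/p+1/q<1$,
see~\cite{McM88}. Luo~\cite{Luo22} showed that the hyperbolic components
containing a degenerating sequence with bounded multipliers are those with
nested, hence disconnected, Julia sets. Favre and
Rivera-Letelier~\cite{FRL25,Fav25} proved that a degenerating meromorphic
family with bounded multipliers induces a Bernoulli map on the Berkovich line.
Gong~\cite{Gon25} combined their theorem with the ultrafilter limits
of~\cite{FG25} to treat arbitrary sequences. When the limit map is Bernoulli,
she found that most multipliers of a given period converge in modulus to
products of its slopes.

To our knowledge, the level at which properness breaks down was known only
for $\chi$ in square degrees, where the flexible Latt\`es maps show that it is
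$\frac12\log d$. We compute it in all degrees.

\medskip

Call a tuple of positive integers $\bd=(d_1,\dots,d_k)$ \emph{admissible} if
\[
k\ge2,\qquad \sum_{j=1}^k d_j=d,\qquad \sum_{j=1}^k\frac1{d_j}\le1,
\]
and put $\Lambda(\bd)=\sum_j\frac{d_j}{d}\log d_j$. For $d\ge4$, let
$m=\lfloor\sqrt d\rfloor$, write $d=mq+r$ with $0\le r<m$, and set
\[
\Lambda_d=\frac{(m-r)\,q\log q+r\,(q+1)\log(q+1)}{d}.
\]

\begin{thm}\label{thm:threshold}
Let $d\ge4$.
\begin{enumerate}
\item The set $\{[f]\in\rat_d(\C):\chi_f\le c\}$ is compact if and only if
$c<\Lambda_d$.
\item The limits of $\chi_{f_n}$ along degenerating sequences are exactly the
elements of $[\Lambda_d,+\infty]$.
\end{enumerate}
\end{thm}

\begin{rmk}
By (2), the limit values at infinity of the Hausdorff dimension of $\mu_f$
form the interval $[0,\log d/\Lambda_d]$. The number $\Lambda_d$ is not
monotone in $d$, see Example~\ref{eg:table}.
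\end{rmk}

One-parameter degenerations are much more rigid. By a \emph{meromorphic
family} we mean a holomorphic family $(f_t)$ of maps of degree $d$ over a
punctured disk, whose coefficients are meromorphic at $t=0$.

\begin{thm}\label{thm:families}
Let $(f_t)$ be a meromorphic family which degenerates as $t\to0$. Then one of
the following holds:
\begin{enumerate}
\item $\chi_{f_t}/\log|t|^{-1}$ tends to a positive number;
\item $\chi_{f_t}$ tends to $\Lambda(\bd)$ for some admissible $\bd$.
\end{enumerate}
Every admissible $\bd$ occurs in (2).
\end{thm}

\begin{rmk}
For any meromorphic family one has
$\chi_{f_t}=\chi\log|t|^{-1}+o(\log|t|^{-1})$ for some $\chi\ge0$,
see~\cite{Fav20}. DeMarco and Okuyama~\cite{DO18} showed that the error term
may be unbounded. Theorem~\ref{thm:families} says that it converges when
$\chi=0$, and gives its limit.
\end{rmk}

Luo's theorem might lead one to expect that, Latt\`es maps aside, a
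degeneration with bounded multipliers requires disconnected Julia sets. This
is not so.

\begin{thm}\label{thm:pcf}
For every $d\ge4$ there is a degenerating sequence $(f_n)$ of postcritically
finite maps of degree $d$, each with Julia set $\P^1(\C)$, such that
$\sup_n\chi^{\max}_{f_n}<\infty$ and $\chi_{f_n}\to\Lambda_d$.
\end{thm}

Our last result gives the threshold for multipliers.

\begin{thm}\label{thm:multipliers}
For every $d\ge4$,
\[
\liminf_{[f]\to\infty}\chi_f^{\max}
=\log\Bigl\lceil \frac{d}{\lfloor\sqrt d\rfloor}\Bigr\rceil .
\]
\end{thm}

The main point is the lower bound in Theorem~\ref{thm:threshold}. It is not
visible in the non-Archimedean limit, which only records $\chi_{f_n}$ after
multiplication by a factor tending to $0$. Nor does it follow from the
convergence of the multipliers of each fixed period. The
estimates~\cite{Oku15} approximating $\chi_f$ by multipliers deteriorate as
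$f$ degenerates, and the exponent can indeed be larger than the slopes of the
limit map predict (Example~\ref{eg:strict}).

We therefore use the limit map only to locate long annuli which carry almost
all of $\mu_{f_n}$ and on which $f_n$ is close to a monomial. The remaining
set has small measure, but it contains the critical points, and the logarithm
of the derivative is unbounded there. Koebe's theorem, applied to random
inverse branches, shows that an excursion of an orbit through this set loses
at most a factor $8$ in the derivative, once a further set of small measure is
discarded. The resulting inequality (Proposition~\ref{prop:koebe}) holds for
every rational map, with constants depending only on the degree.

\section{Non-Archimedean limits and Bernoulli sequences}

Throughout, $\omega$ is a non-principal ultrafilter on $\N$. In this section
and the next, limits in $n$ are taken along $\omega$, and assertions about
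$f_n$ are made for $\omega$-almost every $n$. A limit which has the same value
for every $\omega$ is an ordinary limit.

\subsection{Bernoulli maps}
Let $K$ be an algebraically closed field, complete for a non-trivial
non-Archimedean absolute value, of residue characteristic $0$. We refer
to~\cite{Ben19} for the Berkovich line $\P^{1,an}_K$, and write $\zeta(0,r)$
for the point attached to the disk $\{|z|\le r\}$. A rational map $f$ over $K$
has an equilibrium measure and a Lyapunov exponent $\chi_f\ge0$.

\begin{thm}[Favre--Rivera-Letelier~\cite{FRL25}, see also~\cite{Fav25}]
\label{thm:FRL}
Let $f$ have degree $d\ge2$ over $K$. Suppose that $\chi_f=0$ and that $f$
does not have potential good reduction. Then $f$ is \emph{Bernoulli}: the
convex hull of its Julia set is a non-degenerate segment $I$ of finite
hyperbolic length, and $f^{-1}(I)$ is the union of $k\ge2$ subsegments
$I_1,\dots,I_k$ of $I$ with disjoint interiors. Each $I_j$ is mapped affinely
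onto $I$ with integer slope $\pm d_j$, and $\sum d_j=d$.
\end{thm}

Comparing lengths shows that $(d_1,\dots,d_k)$ is admissible. The endpoints of
$I$ are preimages of repelling periodic points, hence of Type~2.

\subsection{Limits of sequences and of families}
Given positive numbers $\epsilon_n\to0$, let $\sH$ be the ring of complex
sequences $(z_n)$ with $\lim|z_n|^{\epsilon_n}<\infty$, modulo those for which
this limit is $0$. With the absolute value $\lim|z_n|^{\epsilon_n}$, it is a
field of the kind considered above.

\begin{thm}[{Favre--Gong~\cite[Theorem 1.1, Corollary 6.9]{FG25}}]
\label{thm:FG}
Let $(f_n)$ be a degenerating sequence of degree $d$. After conjugating each
$f_n$, one can choose $\epsilon_n\to0$ so that the normalized coefficients of
the $f_n$ define a map $f_\omega$ of degree $d$ over $\sH$ without potential
good reduction. Moreover $\chi_{f_\omega}=\lim\epsilon_n\chi_{f_n}$.
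\end{thm}

A meromorphic family $(f_t)$ defines a map $f$ over the completed field of
Puiseux series, normalized by $|t|=e^{-1}$.

\begin{thm}[Favre~\cite{Fav20}]\label{thm:Favre}
As $t\to0$, the quotient $\chi_{f_t}/\log|t|^{-1}$ tends to $\chi_f$.
\end{thm}

\subsection{Bernoulli sequences}
We now restate the Bernoulli property in complex terms. Given complex numbers
$R_n$ with $|R_n|\to\infty$, put
\[
\pi_n(z)=\frac{\log|z|}{\log|R_n|}\in[-\infty,+\infty],\qquad
\rho_n=\frac{|dz|}{\max\{1,|z|\}\max\{1,|z/R_n|\}}.
\]
The metric $\rho_n$ is continuous on $\P^1(\C)$ and invariant under
$z\mapsto R_n/z$. It makes the sphere a long cylinder with two caps.

\begin{defi}\label{def:bernoulli}
Let $\bd$ be admissible. A sequence $(f_n)$ of degree $d$ is \emph{Bernoulli
of type $\bd$} if there are
\begin{itemize}
\item numbers $R_n$ as above;
\item closed intervals $I_1,\dots,I_k\subset[0,1]$ with disjoint interiors,
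numbered from left to right;
\item affine bijections $S_j\colon I_j\to[0,1]$ of slopes $\delta_j=\pm d_j$;
\item a finite set $Z$ containing the endpoints of all the $I_j$;
\end{itemize}
such that, for each $j$ and each compact set $J\subset I_j\setminus Z$,
\begin{equation}\label{eq:bernoulli}
\pi_n\circ f_n-S_j\circ\pi_n\to0,\qquad
\frac{zf_n'(z)}{f_n(z)}\to\delta_j
\qquad\text{uniformly on }\pi_n^{-1}(J).
\end{equation}
It is \emph{uniformly Lipschitz} if moreover
$\lim\sup_z\|Df_n(z)\|_{\rho_n}$, the $\omega$-limit of the Lipschitz
constants, is finite.
\end{defi}

By the chain rule, the sequence of iterates $(f_n^l)$ is then Bernoulli too.
Its intervals $I_w$ are indexed by the words $w=j_1\cdots j_l$, and its
degrees are $d_w=d_{j_1}\cdots d_{j_l}$.

The first lines of the following proof are the reduction used
in~\cite{Gon25}.

\begin{prop}\label{prop:sequence}
A degenerating sequence with bounded Lyapunov exponents becomes Bernoulli
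after conjugating each of its terms.
\end{prop}

\begin{proof}
The map $f_\omega$ of Theorem~\ref{thm:FG} has exponent $0$, so it is
Bernoulli by Theorem~\ref{thm:FRL}. A M\"obius map over $\sH$ is represented
by a sequence of complex M\"obius maps. After a further conjugation, and after
multiplying $(\epsilon_n)$ by a constant, we may thus assume that
$I=\{\zeta(0,e^x):0\le x\le1\}$. Identify $I$ with $[0,1]$ and take
$R_n=e^{1/\epsilon_n}$. The function $S(x)=\log|f_\omega|(\zeta(0,e^x))$
restricts on $I_j$ to an affine bijection $S_j$ onto $[0,1]$ of slope
$\pm d_j$.

Write the numerator and the denominator of $f_n$ as constants times products
of $d$ factors $a_nz-b_n$ with $\max\{|a_n|,|b_n|\}=1$. Passing to classes in
$\sH$ gives a factorization of $f_\omega$. Let $Z$ consist of the endpoints of
the $I_j$ and of the numbers $\log|b/a|$ attached to its factors $az-b$. If
$\pi_n(z_n)\to x\in[0,1]\setminus Z$, then
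\[
\epsilon_n\log|a_nz_n-b_n|\to\log\max\{|a|e^x,|b|\},
\]
and $a_nz_n/(a_nz_n-b_n)$ tends to the derivative in $x$ of the right-hand
side, which is $1$ or $0$. Summing over the factors with the appropriate signs
gives $\pi_n(f_n(z_n))\to S(x)$ and $z_nf_n'(z_n)/f_n(z_n)\to S'(x)$. As
$(z_n)$ is arbitrary, this is~\eqref{eq:bernoulli}.
\end{proof}

\begin{prop}\label{prop:family}
Let $(f_t)$ be a degenerating meromorphic family whose associated map $f$
satisfies $\chi_f=0$. After a ramified base change and a conjugation, there is
an admissible $\bd$ such that $(f_{t_n})$ is a uniformly Lipschitz Bernoulli
sequence of type $\bd$ whenever $t_n\to0$.
\end{prop}

\begin{proof}
Every Type~2 point is given by a disk whose center is a finite Puiseux sum and
whose radius is a rational power of $|t|$. If $f$ had potential good
reduction, the family would therefore extend across $t=0$ after a base change
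and a conjugation, which is excluded. So $f$ is Bernoulli. For the same reason
we may assume that $I=[\zeta(0,1),\zeta(0,|R|)]$, where $R=t^{-N}$ for an
integer $N\ge1$. The zeros and poles of $f_t$ are convergent Puiseux series,
and the computation in the previous proof gives~\eqref{eq:bernoulli} with
$R_n=t_n^{-N}$.

Define $\rho$ by the same formula as $\rho_n$, both over $\C$ with $R=t^{-N}$
and over the Puiseux field. Each component of $\P^{1,an}\setminus I$ is an
open disk, on which $\rho$ is the metric that gives it radius $1$. Since
$f^{-1}(I)\subset I$, the map $f$ sends each of these disks into another. By
the non-Archimedean Schwarz lemma, $\|Df\|_\rho\le1$ at all Type~1 points.

Suppose that $\sup_z\|Df_t(z)\|_\rho$ is unbounded as $t\to0$. Consider the
set of triples $(t,z,y)\in\D^*\times\P^1(\C)\times\R_{>0}$ such that $z$ and
$f_t(z)$ lie in $\C^*$ and $y\,\|Df_t(z)\|_\rho=1$. It is semianalytic near
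$t=0$, and its closure contains a point with $t=y=0$. The curve selection
lemma gives a real analytic arc $(t(s),z(s),y(s))$ which starts at that point
and lies in the set for $s>0$. Then $z(s)$ is a point over the finite
extension $\C((s))$ of $\C((t))$. The number $\|Df_{t(s)}(z(s))\|_\rho$ is
built from moduli of Laurent series in $s$ by products, quotients and maxima,
and it tends to infinity. The same expression evaluated with the $s$-adic
absolute value is therefore greater than $1$. This is a contradiction.
\end{proof}

\section{Lyapunov exponents of Bernoulli sequences}

We use freely that $\mu_f$ is ergodic, has continuous potentials, varies
continuously with $f$, and satisfies $f^*\mu_f=d\,\mu_f$.

\subsection{Radial distribution of the measure}
Let $(f_n)$ be Bernoulli of type $\bd$, and let $\nu$ be the weak limit of the
measures $(\pi_n)_*\mu_{f_n}$ on $[-\infty,+\infty]$.

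\begin{lemma}\label{lem:distribution}
The measure $\nu$ has no atom, and $\nu(I_j)=d_j/d$ for all $j$.
\end{lemma}

\begin{proof}
Put $D_j=d_1+\dots+d_j$. Let $N_n(x,v)$ be the number of preimages of $v$
under $f_n$ in the disk $\{\pi_n<x\}$, counted with multiplicity.

First let $y\in(0,1)$ be such that no $S_i^{-1}(y)$ lies in $Z$, and let
$\pi_n(v)=y$. For small $\eta>0$, consider the annulus
$\{|\pi_n-S_i^{-1}(y)|\le\eta\}$. By~\eqref{eq:bernoulli}, the map $f_n$ has
no zero or pole there and has winding number $\delta_i$ along the boundary
circles. Moreover $|f_n|<|v|$ on one of these circles and $|f_n|>|v|$ on the
other. By the argument principle, the annulus contains $d_i$ preimages of $v$.
Since $\sum d_i=d$, these annuli contain all the preimages.

Now let $x\in I_j\setminus Z$. We have just seen that
$N_n(x,v)\in\{D_{j-1},D_j\}$ for $v$ as above, provided $y\ne S_j(x)$. The
function $N_n(x,\cdot)$ is locally constant off the image of the circle
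$\{\pi_n=x\}$, and this image lies in the band
$B_x=\{|\pi_n-S_j(x)|<\eta\}$. The complement of $B_x$ consists of two disks,
each containing such a point $v$ if $\eta$ is small. Hence
$N_n(x,v)\in\{D_{j-1},D_j\}$ for all $v\notin B_x$.

Given $x$ in the interior of $I_j$, choose $x_1<x_2<x<x_3<x_4$ in
$I_j\setminus Z$, and take $\eta$ so small that the four bands $B_{x_i}$ are
disjoint. Any $v$ lies in at most one of them. As $N_n$ is monotone in $x$, we
get $D_{j-1}\le N_n(x,v)\le D_j$ for every $v\in\P^1(\C)$. Integrating against
$\mu_{f_n}$ and passing to the limit yields
\[
\frac{D_{j-1}}d\le\nu([-\infty,x))\le\nu([-\infty,x])\le\frac{D_j}d
\qquad\text{for all $x$ in the interior of $I_j$.}
\]

Apply this to $(f_n^l)$, noting that $d_w/d^l\le\theta^l$ with
$\theta=\max d_j/d<1$. Every number in $[0,1]$ is then within $\theta^l$ of a
value of the distribution function of $\nu$. So $\nu$ has no atom. Using the
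leftmost and the rightmost interval $I_w$ contained in $I_j$, we also get
$\nu(I_j)\ge d_j/d-2\theta^l$. Let $l\to\infty$ and use $\sum d_j/d=1$.
\end{proof}

\begin{lemma}\label{lem:degenerate}
If $(f_n)$ is Bernoulli, then $([f_n])$ has no $\omega$-limit in $\rat_d(\C)$.
\end{lemma}

\begin{proof}
Otherwise there are M\"obius maps $M_n$ such that $g_n=M_n^{-1}f_nM_n$
converges to a map $g$ of degree $d$. Write
$|M_n(z)|=C_n\,\sigma(z,p_n)/\sigma(z,q_n)$, where $\sigma$ is the chordal
distance. Then $\pi_n\circ M_n-\pi_n(C_n)\to0$ uniformly outside any
neighborhood of $\{\lim p_n,\lim q_n\}$. Since $\mu_{g_n}\to\mu_g$ and $\mu_g$
has no atom, $\nu$ is a Dirac mass. This contradicts
Lemma~\ref{lem:distribution}.
\end{proof}

\subsection{A uniform lower bound}
In this subsection $f$ is an arbitrary rational map of degree $d\ge2$. Set
\[
\varphi(z)=\log\left|\frac{zf'(z)}{f(z)}\right|.
\]
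The functions $\varphi$ and $\log|z|$ are $\mu_f$-integrable, so that
$\chi_f=\int\varphi\,d\mu_f$. Let $W$ consist of $0$, $\infty$ and the
critical values of $f$. It has at most $2d$ elements. Put
$W_N=\bigcup_{i=0}^Nf^i(W)$.

\begin{prop}\label{prop:koebe}
Let $N\ge3$, and let $E\subset\C^*$ be a Borel set with $\mu_f(E)>0$. Suppose
that for every $z\in E$ we have $0\le\varphi(z)\le\log d$, and the disk
$\Delta_z$ of center $z$ and radius $|z|/2$ is disjoint from $W_N$. Then
\[
\chi_f\ge\int_E\varphi\,d\mu_f-(1-\mu_f(E))\log8-4d^{-N}\log(8d).
\]
\end{prop}

\begin{proof}
We first count inverse branches, following~\cite{FLM83,Lyu83}. Fix $z\in E$.
A \emph{branch of order $l$} is a holomorphic map $g\colon\Delta_z\to\P^1(\C)$
with $f^l\circ g=\mathrm{id}$. Call it \emph{regular} if $f^i(g(\Delta_z))$
avoids $W$ for $0\le i\le l$. Distinct branches of the same order have
disjoint images. Each regular branch of order $l$ lifts to $d$ branches of
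order $l+1$. Among all these lifts at most $2d$ meet $W$, and none does if
$l+1\le N$. The number of regular branches of order $l$ is therefore at least
\[
d^l\Bigl(1-2d\sum_{i>N}d^{-i}\Bigr)\ge d^l(1-4d^{-N}).
\]

Let $(\hat X,\hat\mu,\hat f)$ be the natural extension of $\mu_f$. It is an
invertible ergodic system whose points are the backward orbits
$\hat z=(z_0,z_{-1},\dots)$. Conditionally on $z_0$, each $z_{-l}$ is
uniformly distributed on $f^{-l}(z_0)$, counted with multiplicity. We regard
$\varphi$ as a function of $z_0$. Let $\hat E$ be the set of $\hat z$ such that
$z_0\in E$ and, for every $l$, one has $z_{-l}=g_l(z_0)$ for a regular branch
$g_l$ of order $l$ on $\Delta_{z_0}$. The count above gives
\begin{equation}\label{eq:hatE}
\hat\mu(\hat E)\ge(1-4d^{-N})\mu_f(E)>0,\qquad
\int_{\hat E}\varphi\,d\hat\mu\ge\int_E\varphi\,d\mu_f-4d^{-N}\log d.
\end{equation}

A regular branch is univalent and omits $0$ and $\infty$. Koebe's one-quarter
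theorem thus gives $|g_l'(z_0)|\,|z_0|/8\le|g_l(z_0)|$. In other words,
\begin{equation}\label{eq:excursion}
\sum_{i=1}^{l}\varphi(z_{-i})
=-\log\left|\frac{z_0\,g_l'(z_0)}{g_l(z_0)}\right|\ge-\log8
\qquad(\hat z\in\hat E,\ l\ge1).
\end{equation}

Let $\tau\ge1$ be the first return time to $\hat E$ under $\hat f^{-1}$. Up to
a null set, the complement of $\hat E$ is the disjoint union of the sets
$\hat f^{-i}(\hat E\cap\{\tau>i\})$, $i\ge1$. By~\eqref{eq:excursion},
\begin{align*}
\int_{\hat X\setminus\hat E}\varphi\,d\hat\mu
&=\int_{\hat E\cap\{\tau>1\}}\ \sum_{i=1}^{\tau-1}\varphi(z_{-i})\,d\hat\mu\\
&\ge-\hat\mu(\hat E\cap\{\tau>1\})\log8
\ \ge\ -\hat\mu(\hat X\setminus\hat E)\log8 .
\end{align*}
Since $\hat\mu(\hat X\setminus\hat E)\le1-\mu_f(E)+4d^{-N}$, adding this
to~\eqref{eq:hatE} proves the claim.
\end{proof}

\subsection{The limit of the exponents}

\begin{thm}\label{thm:limit}
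If $(f_n)$ is Bernoulli of type $\bd$, then $\lim\chi_{f_n}\ge\Lambda(\bd)$.
If it is also uniformly Lipschitz, then $\lim\chi_{f_n}=\Lambda(\bd)$.
\end{thm}

\begin{proof}
Fix $N\ge3$ and $0<\eta<1$. The set $W_N$ attached to $f_n$ has at most
$2d(N+1)$ points, so its image under $\pi_n$ converges to a finite set $Z'$.
By Lemma~\ref{lem:distribution}, there is a finite union of compact intervals
$J\subset\bigcup I_j\setminus(Z\cup Z')$ with $\nu(J)\ge1-\eta$. Put
$E_n=\pi_n^{-1}(J)$.

On $\pi_n^{-1}(J\cap I_j)$, the function $\varphi_n$ attached to $f_n$ tends
uniformly to $\log d_j\in(0,\log d)$. The oscillation of $\pi_n$ on the disks
$\Delta_z$ tends to $0$, so these disks avoid $W_N$ when $z\in E_n$. Thus
Proposition~\ref{prop:koebe} applies. As $\nu$ has no atom,
\[
\lim\int_{E_n}\varphi_n\,d\mu_{f_n}=\sum_j\nu(J\cap I_j)\log d_j
\in[\Lambda(\bd)-\eta\log d,\ \Lambda(\bd)].
\]
We obtain $\lim\chi_{f_n}\ge\Lambda(\bd)-(\eta+4d^{-N})\log(8d)$. Let
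$\eta\to0$ and $N\to\infty$.

For $z\in E_n$, both $|z|$ and $|f_n(z)|$ lie between $1$ and $|R_n|$, so that
$\log\|Df_n(z)\|_{\rho_n}=\varphi_n(z)$. If $\|Df_n\|_{\rho_n}\le C$
everywhere, with $C\ge1$, then computing $\chi_{f_n}$ in the metric $\rho_n$
gives $\lim\chi_{f_n}\le\Lambda(\bd)+\eta\log C$. Let $\eta\to0$.
\end{proof}

\section{Proof of the main results}

\subsection{Construction of model maps}\label{sec:model}
The maps below are variants of those of McMullen~\cite{McM88} and
Qiu--Yang--Yin~\cite{QYY15}; see~\cite[\S5.2]{FRL10} for non-Archimedean
examples of this kind.

Fix an admissible $\bd=(d_1,\dots,d_k)$. We consider the following data, all
depending on an index $n$ which we omit:
\begin{itemize}
\item a complex number $R$ with $|R|\to\infty$;
\item non-zero numbers $e_0,\dots,e_k$ and $r_0,\dots,r_k$ with $|e_j|\le1$,
$e_0=e_k=1$, $r_0=1$, $r_k=R$, and
\begin{equation}\label{eq:matching}
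e_{j-1}e_j\,(r_j/r_{j-1})^{d_j}=R\qquad(1\le j\le k);
\end{equation}
\item for $0<j<k$, a monic polynomial $A_j$ of degree $d_j+d_{j+1}$ with
$A_j(0)=1$, whose coefficients are bounded in $n$;
\item two numbers $c_0,c_1$, bounded in $n$.
\end{itemize}
Set
\[
h(z)=z^{d_1}\prod_{j=1}^{k-1}A_j(z/r_j)^{(-1)^j},\qquad
M(v)=\frac{v+c_0}{1+c_1v/R},\qquad F=M\circ h .
\]
By~\eqref{eq:matching}, $|r_j/r_{j-1}|\ge|R|^{1/d}$. For large $n$ there is
thus no cancellation in $h$, and counting poles shows that $\deg F=d$.

Write $h_j=h$ for even $j$ and $h_j=R/h$ for odd $j$. Put $B_0(u)=u^{d_1}$,
$B_k(u)=u^{-d_k}$, and $B_j(u)=u^{-d_j}A_j(u)$ for $0<j<k$. Let
$\tilde A_i(u)=u^{\deg A_i}A_i(1/u)$. Induction on $j$, using $h_j=R/h_{j-1}$
and~\eqref{eq:matching}, gives
\begin{equation}\label{eq:local}
h_j(z)=e_j\,B_j(z/r_j)\,q_j(z),\qquad
q_j(z)=\prod_{0<i<j}\tilde A_i(r_i/z)^{\pm1}\prod_{j<i<k}A_i(z/r_i)^{\pm1}.
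\end{equation}
The circles $|z|=|r_{j-1}r_j|^{1/2}$ cut the sphere into closed regions
$U_0,\dots,U_k$, with $r_j\in U_j$. On $U_j$, both $q_j-1$ and $zq_j'$ are
$O(|R|^{-1/(2d)})$.

\begin{lemma}\label{lem:model}
For every $\omega$, the maps $F$ form a uniformly Lipschitz Bernoulli sequence
of type $\bd$. In particular they degenerate, and $\chi_F\to\Lambda(\bd)$.
\end{lemma}

\begin{proof}
Let $x_j=\lim_\omega\pi_n(r_j)$ and $\kappa_j=-\lim_\omega\pi_n(e_j)\ge0$.
By~\eqref{eq:matching}, $d_j(x_j-x_{j-1})=1+\kappa_{j-1}+\kappa_j$. If
$\pi_n(z)\to x\in(x_{j-1},x_j)$, then~\eqref{eq:local} gives
\[
\pi_n(h_{j-1}(z))\to-\kappa_{j-1}+d_j(x-x_{j-1}),\qquad
zh_{j-1}'(z)/h_{j-1}(z)\to d_j .
\]
This affine function increases from $-\kappa_{j-1}$ to $1+\kappa_j$ on
$[x_{j-1},x_j]$. Taking for $I_j$ the subinterval on which it lies in $[0,1]$,
we see that the maps $h$ form a Bernoulli sequence of type $\bd$.

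We now bound $\|Dh\|_{\rho_n}$, which equals $\|Dh_j\|_{\rho_n}$. Note that
$\rho_n\le|dz|/\max\{1,|z|\}$. For $0<j<k$, $z\in U_j$ and $u=z/r_j$,
formula~\eqref{eq:local} and the inequality $|e_j|\le1$ give
\begin{equation}\label{eq:lip}
\|Dh(z)\|_{\rho_n}\le\frac{|zh_j'(z)|}{\max\{1,|h_j(z)|\}}
\le(1+o(1))\frac{|uB_j'(u)|}{\max\{1,|B_j(u)|\}}+o(1).
\end{equation}
The last quotient is bounded on $\C^*$. It tends to $d_j$ as $u\to0$ and to
$d_{j+1}$ as $u\to\infty$, uniformly in $n$. On $U_0$ we have $h=z^{d_1}q_0$,
whence $\|Dh\|_{\rho_n}\le d_1+o(1)$. Symmetrically,
$\|Dh\|_{\rho_n}\le d_k+o(1)$ on $U_k$.

It remains to compose with $M$. For $|v|\le|R|^{1/2}$ we have $M'(v)\to1$ and
$M(v)=(v+c_0)(1+o(1))$, so $\|DM\|_{\rho_n}$ is bounded there. Conjugating by
$v\mapsto R/v$ exchanges $c_0$ and $c_1$, which gives the same bound for
$|v|\ge|R|^{1/2}$. Finally $M(v)/v\to1$ and $vM'(v)/M(v)\to1$ when $\pi_n(v)$
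stays in a compact subset of $(0,1)$. Thus~\eqref{eq:bernoulli} passes from
$h$ to $F$. The last assertion follows from Lemma~\ref{lem:degenerate} and
Theorem~\ref{thm:limit}.
\end{proof}

The \emph{standard family} of type $\bd$ is the following special case. Take
$c_0=c_1=0$ and $A_j(u)=1+u^{d_j+d_{j+1}}$. Put $\kappa_0=\kappa_k=0$ and
$\kappa_j=\kappa$ for $0<j<k$, where the rational number $\kappa\ge0$ is
determined by $\sum_j(1+\kappa_{j-1}+\kappa_j)/d_j=1$. Let
\[
R=t^{-N},\qquad e_j=R^{-\kappa_j},\qquad
r_j/r_{j-1}=R^{(1+\kappa_{j-1}+\kappa_j)/d_j},
\]
with $N\ge1$ chosen so that these are integer powers of $t$. The maps $h$ form
a meromorphic family, which we denote by $(H_t)$. Note that $\kappa>0$ if and
only if $\sum1/d_j<1$.

\subsection{Meromorphic families}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Let $f$ be the map over Puiseux series associated with $(f_t)$. If $\chi_f>0$,
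then (1) holds by Theorem~\ref{thm:Favre}. If $\chi_f=0$, then
Proposition~\ref{prop:family} and Theorem~\ref{thm:limit} give an admissible
$\bd$ such that $\lim_\omega\chi_{f_{t_n}}=\Lambda(\bd)$ for every sequence
$t_n\to0$. This is (2). By Lemma~\ref{lem:model}, the standard family of any
type $\bd$ degenerates, and its exponent tends to $\Lambda(\bd)$.
\end{proof}

\subsection{The threshold for the Lyapunov exponent}
Let $d\ge4$, and let $m,q,r$ be as in the introduction. Denote by $\bd_*$ a
tuple with $m-r$ entries equal to $q$ and $r$ entries equal to $q+1$.

\begin{lemma}\label{lem:partition}
The tuple $\bd_*$ is admissible, and the reciprocals of its entries sum to $1$
if and only if $d$ is a square. Every admissible $\bd$ satisfies
\[
\Lambda(\bd)\ge\Lambda_d,\qquad\max_jd_j\ge\lceil d/m\rceil,
\]
and both are equalities for $\bd_*$.
\end{lemma}

\begin{proof}
Since $q\ge m\ge2$, the reciprocals of the entries of $\bd_*$ sum to at most
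$1$, with equality only when all entries equal $m$. If $\bd$ is admissible,
then $k^2\le(\sum d_j)(\sum1/d_j)\le d$, so $k\le m$. This gives the bound on
$\max d_j$. Complete $\bd$ by zeros to an $m$-tuple. The function $x\log x$ is
convex on $[0,\infty)$, so moving a unit from one entry to another that is
smaller by at least $2$ does not increase $\sum d_j\log d_j$. Finitely many
such moves lead to a permutation of $\bd_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
By Proposition~\ref{prop:sequence}, Theorem~\ref{thm:limit} and
Lemma~\ref{lem:partition}, every degenerating sequence satisfies
$\liminf\chi_{f_n}\ge\Lambda_d$. As $\chi$ is continuous, the set
$\{\chi\le c\}$ is compact for $c<\Lambda_d$.

Let us show that $\{\chi\le\Lambda_d\}$ is not compact. If $d$ is a square,
then $\Lambda_d=\frac12\log d$, and this set contains the flexible Latt\`es
maps, which form an unbounded family. Otherwise consider the standard family
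$(H_t)$ of type $\bd_*$, for which $\kappa>0$. Its critical points are $0$ and
$\infty$, with multiplicities $d_1-1$ and $d_k-1$, together with $d_j+d_{j+1}$
points $r_ju$ for each $0<j<k$, where $u$ is close to a critical point of
$B_j$. Indeed these account for all $2d-2$ of them. Since $e_j\to0$ for
$0<j<k$, formula~\eqref{eq:local} shows that for small $t$ all critical values
lie in $\{|z|<1/2\}\cup\{|z|>2|R|\}$. It also shows that each of these two
disks is mapped to a relatively compact subset of one of them. So $H_t$ is
hyperbolic, and $t\mapsto\chi_{H_t}$ is harmonic on a punctured disk. It tends
to $\Lambda_d$ at the origin, hence extends harmonically. By the mean value
property, every small circle around $0$ contains a parameter with
$\chi_{H_t}\le\Lambda_d$. This proves (1).

For (2), the values $\Lambda_d$ and $+\infty$ are the limits along the
standard family of type $\bd_*$ and along the sequence $z^d+n$. A connected
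normal Stein space of dimension at least $2$ has only one end. Hence, given a
compact subset of $\rat_d(\C)$, maps far enough along these two degenerations
are joined by a path which avoids it. By continuity, every
$c\in(\Lambda_d,\infty)$ is a value of $\chi$ outside every compact set.
\end{proof}

\subsection{Postcritically finite maps}
We choose the parameters of \S\ref{sec:model} so that all critical orbits land
on repelling cycles. To do so we rescale in a linearizing coordinate at a
repelling fixed point, as is classical near Misiurewicz
parameters~\cite{Tan90,BE09}.

\begin{proof}[Proof of Theorem~\ref{thm:pcf}]
If $d$ is a square, a degenerating sequence of flexible Latt\`es maps has the
required properties, see~\cite{Mil06}. Assume that $d$ is not a square. Take
$\bd=\bd_*$, so that $\sigma=\sum1/d_j<1$. We write $\bar\jmath\in\{0,1\}$ for
the parity of $j$.

\smallskip
\emph{Step 1: the dynamics on the two caps.}
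Let $\C_0$ and $\C_1$ be the charts with coordinates $\xi_0=z$ and
$\xi_1=R/z$. For $s=\bar\jmath$ we have
\begin{equation}\label{eq:chart}
\xi_s\circ F=\frac{h_j+c_s}{1+c_{1-s}h_j/R}.
\end{equation}
For $c=(c_0,c_1)$, define a self-map $g_c$ of $\C_0\sqcup\C_1$ by
\[
\C_0\ni\xi\mapsto\xi^{d_1}+c_0\in\C_0,\qquad
\C_1\ni\xi\mapsto\xi^{d_k}+c_{\bar k}\in\C_{\bar k}.
\]
By~\eqref{eq:local} and~\eqref{eq:chart}, $F=g_c+O(|R|^{-1/(2d)})$ on compact
subsets of the two charts.

Let $\alpha=e^{2\pi i/d_1}$, and choose $c_0^*$ with
$(c_0^*)^{d_1-1}=\alpha-1$. The map $\xi^{d_1}+c_0^*$ sends $c_0^*$ to the
fixed point $p_0=\alpha c_0^*$, whose multiplier has modulus
$d_1|\alpha-1|\ge4$. If $k$ is odd, choose $c_1^*$ and $p_1\in\C_1$ in the
same way, with $d_k$ in place of $d_1$. If $k$ is even, put $p_1=p_0$ and
choose $c_1^*$ with $(c_1^*)^{d_k}+c_0^*=p_0$. In all cases $c_s^*\in\C_s$ is
non-zero, hence not critical, and $g_{c^*}$ maps it to the repelling fixed
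point $p_s$.

Let $G$ be a holomorphic map close to $g_{c^*}$ on a large compact set. Denote
by $\lambda_s(G)$ the multiplier of the fixed point of $G$ near $p_s$, and by
$\Phi_s^G$ the linearizing coordinate with derivative $1$ at that point. We
take its range to be a fixed small round disk. Then $\psi_s^G=\Phi_s^G\circ G$
is a local coordinate near $c_s^*$.

We claim that
\begin{equation}\label{eq:transversal}
c\mapsto\bigl(\psi_0^{g_c}(c_0),\psi_1^{g_c}(c_1)\bigr)
\quad\text{has invertible differential at its zero $c^*$.}
\end{equation}
Indeed, let $p(c_0)$ be the continuation of $p_0$. The coordinate
$\psi_0^{g_c}$ has a simple zero at $\alpha^{-1}p(c_0)$, so the first
component is a non-vanishing function times $c_0-\alpha^{-1}p(c_0)$. It does
not depend on $c_1$, and $|p'(c_0^*)|=|1-\lambda_0(g_{c^*})|^{-1}\le1/3$. For
odd $k$, the second component has the same form in the variable $c_1$. For
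even $k$, its derivative in $c_1$ is $(\psi_1^{g_{c^*}})'(c_1^*)\ne0$. This
proves~\eqref{eq:transversal}.

\smallskip
\emph{Step 2: prescribing the other critical values.}
Fix $0<j<k$ and put $m_j=d_j+d_{j+1}$. The pairs $(a_j,A_j)$ with $a_j\in\C^*$
form an algebraic variety of dimension $m_j$. On a non-empty Zariski open
subset, the Laurent polynomial $a_jB_j$ has $m_j$ simple critical points
$u_i\in\C^*$. Let $\beta_{j,i}=a_jB_j(u_i)$ be its critical values.

They are local coordinates on this subset. Indeed, a tangent vector is a
Laurent polynomial $\dot B$ with exponents in $[-d_j,d_{j+1}]$ whose two
extreme coefficients are equal, and it moves $\beta_{j,i}$ at speed
$\dot B(u_i)$. If these speeds all vanish, then $\dot B$ is a multiple of
$uB_j'(u)$. The extreme coefficients of the latter are $-d_j$ and $d_{j+1}$,
so $\dot B=0$.

It follows that the tuples $(\beta_{j,i})_i$ so obtained contain a non-empty
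Zariski open subset of $\C^{m_j}$. Let $s=\bar\jmath$. The domain of
$\Phi_s^{g_{c^*}}$ contains infinitely many repelling periodic points of
$g_{c^*}$, and a product of infinite sets is Zariski dense. We can therefore
choose $(a_j^*,A_j^*)$ in the open subset above, and repelling periodic points
with linearizing coordinates $w_{j,i}$, such that
\begin{equation}\label{eq:choice}
(\psi_s^{g_{c^*}})'(c_s^*)\,\beta_{j,i}(a_j^*,A_j^*)=w_{j,i}
\qquad(1\le i\le m_j).
\end{equation}
These cycles persist for $G$ close to $g_{c^*}$. We write $w_{j,i}(G)$ for the
values of $\Phi^G_s$ at the continued points.

\smallskip
\emph{Step 3: solving the critical relations.}
Let the parameter $P=(c,(a_j,A_j)_j)$ vary in a small ball around
$P^*=(c^*,(a_j^*,A_j^*)_j)$, on which we fix holomorphic logarithms of the
$a_j$ and of the $\lambda_s(g_c)$. For $n\in\N$, put $\log e_0=\log e_k=0$ and
\begin{gather*}
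\log e_j=\log a_j-n\log\lambda_{\bar\jmath}(g_c)\qquad(0<j<k),\\
\log R=-\frac1{1-\sigma}\sum_{j=1}^k\frac{\log e_{j-1}+\log e_j}{d_j},\qquad
\log\frac{r_j}{r_{j-1}}=\frac{\log R-\log e_{j-1}-\log e_j}{d_j}.
\end{gather*}
With $r_0=1$ we get $r_k=R$, and~\eqref{eq:matching} holds. Uniformly in $P$,
the $e_j$ with $0<j<k$ decay exponentially in $n$, and $|R|$ grows
exponentially. The resulting map $F=F_{n,P}$ depends holomorphically on $P$
and is exponentially close to $g_c$ on compact subsets of the charts. In
particular
\begin{equation}\label{eq:ratio}
\bigl(\lambda_s(F)/\lambda_s(g_c)\bigr)^n\to1 .
\end{equation}

The critical points $0$ and $\infty$ of $F$ are mapped to $c_0\in\C_0$ and
$c_{\bar k}\in\C_{\bar k}$. By~\eqref{eq:local} and~\eqref{eq:chart}, the
remaining $\sum m_j$ critical values are holomorphic functions of $P$ of the
form
\begin{equation}\label{eq:values}
v_{j,i}=c_s+\lambda_s(g_c)^{-n}\bigl(\beta_{j,i}+o(1)\bigr)\in\C_s,
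\qquad s=\bar\jmath .
\end{equation}
Consider the holomorphic map $\Theta_n$ of $P$ with the $2+\sum m_j$
components
\[
\psi_s^F(c_s)\quad(s=0,1),\qquad
\lambda_s(F)^n\bigl(\psi_s^F(v_{j,i})-\psi_s^F(c_s)\bigr)-w_{j,i}(F)
\quad(s=\bar\jmath).
\]
By~\eqref{eq:ratio} and~\eqref{eq:values}, it converges uniformly to the map
$\Theta$ with components
\[
\psi_s^{g_c}(c_s),\qquad(\psi_s^{g_c})'(c_s)\,\beta_{j,i}-w_{j,i}(g_c).
\]
We have $\Theta(P^*)=0$ by~\eqref{eq:choice}. The differential of $\Theta$ at
$P^*$ is block triangular, and its diagonal blocks are invertible
by~\eqref{eq:transversal} and Step~2. Hence for large $n$ the map $\Theta_n$
has a zero $P_n$, with $P_n\to P^*$.

Put $f_n=F_{n,P_n}$. The first two equations say that $f_n(c_s)$ is a
repelling fixed point. The others then say that $f_n^{n+1}(v_{j,i})$ is a
repelling periodic point. Every critical orbit thus lands on a repelling
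cycle, so $f_n$ is postcritically finite and its Julia set is the whole
sphere. By Lemma~\ref{lem:model}, the sequence degenerates and
$\chi_{f_n}\to\Lambda_d$. The same lemma bounds the Lipschitz constant of
$f_n$ in the metric $\rho_n$, and the logarithm of this constant bounds
$\chi^{\max}_{f_n}$.
\end{proof}

\subsection{The threshold for multipliers}
The first half of the next proof uses the fact that multipliers converge to
products of slopes, which is due to Gong~\cite{Gon25}. We include a short
argument in the present language.

\begin{proof}[Proof of Theorem~\ref{thm:multipliers}]
Let $(f_n)$ be a degenerating sequence with $\chi^{\max}_{f_n}$ bounded. Then
$\chi_{f_n}$ is bounded, so by Proposition~\ref{prop:sequence} we may assume
that $(f_n)$ is Bernoulli of some type $\bd$. Choose $j$ with $d_j$ maximal,
and $i\ne j$. For the word $w=j\cdots j\,i$ of length $l$, let $x_l$ be the
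fixed point of the affine bijection $I_w\to[0,1]$, whose slope is
$\delta_w=\delta_j^{l-1}\delta_i$. A point of $[0,1]$ has at most two
itineraries under the maps $S_1,\dots,S_k$. So for all large $l$ the orbit of
$x_l$ avoids the finite set $Z$.

Fix such an $l$, and take a thin annulus $\{|\pi_n-x_l|\le\eta\}$. There the
function $f_n^l(z)/z$ has no zero or pole, and its winding number is
$\delta_w-1\ne0$. Its modulus is less than $1$ on one boundary circle and
greater than $1$ on the other. Hence $f_n^l$ has a fixed point in the annulus,
and by~\eqref{eq:bernoulli} its multiplier tends to $\delta_w$. Letting
$l\to\infty$ and using Lemma~\ref{lem:partition}, we get
\[
\lim_\omega\chi^{\max}_{f_n}\ge\log d_j\ge\log\lceil d/m\rceil .
\]

Conversely, let $(H_t)$ be the standard family of type $\bd_*$, and put
$D=\lceil d/m\rceil$. Fix $\eta>0$. By~\eqref{eq:lip} and the lines following
it, there are constants $C,Q>1$ such that, for small $t$, we have
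$\|DH_t\|_\rho\le C$ everywhere and $\|DH_t\|_\rho\le D+\eta$ outside
\[
T=\bigcup_{0<j<k}\{Q^{-1}\le|z/r_j|\le Q\}.
\]
By~\eqref{eq:local}, the set $H_t(T)$ stays within bounded $\rho$-distance of
the forward invariant set $\{0,\infty\}$. On the other hand, the distance from
$T$ to $\{0,\infty\}$ tends to infinity. As $H_t$ is $C$-Lipschitz, the
minimal time $\tau_t$ between two visits of an orbit to $T$ tends to infinity.
Therefore
\[
\chi^{\max}_{H_t}\le\log(D+\eta)+\frac{\log C}{\tau_t},
\]
and $\limsup_{t\to0}\chi^{\max}_{H_t}\le\log D$. Since $(H_t)$ degenerates,
the theorem follows.
\end{proof}

\section{Examples}

\begin{example}\label{eg:table}
The table lists the thresholds in low degrees. Its last column is the largest
limit at infinity of the dimension of $\mu_f$, rounded to three decimals.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
d&\bd_*&\Lambda_d&\liminf\chi^{\max}&\log d/\Lambda_d\\\hline
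4&(2,2)&\log2&\log2&2\\
5&(2,3)&\frac15(2\log2+3\log3)&\log3&1.719\\
6&(3,3)&\log3&\log3&1.631\\
7&(3,4)&\frac17(3\log3+4\log4)&\log4&1.541\\
8&(4,4)&\log4&\log4&1.5\\
9&(3,3,3)&\log3&\log3&2\\
10&(3,3,4)&\frac1{10}(6\log3+4\log4)&\log4&1.897
\end{array}
\]
There is no admissible tuple for $d\le3$, so Proposition~\ref{prop:sequence}
recovers the properness of $\chi$ in these degrees.
\end{example}

\begin{example}
In degree $5$, the only admissible tuples are $(2,3)$ and $(3,2)$. By
Theorem~\ref{thm:families}, all degenerating meromorphic families of degree
$5$ with bounded exponent have the same limit $\Lambda_5$. This applies for
instance to McMullen's family $z^2+t/z^3$. In degree $6$ there are exactly two
finite limits, $\log3$ and $\frac53\log2$, coming from $(3,3)$ and $(2,4)$.
\end{example}

\begin{example}\label{eg:strict}
The inequality in Theorem~\ref{thm:limit} can be strict. Let $d=4$ and
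$c>\log2$. Theorem~\ref{thm:threshold} gives a degenerating sequence with
$\chi_{f_n}\to c$. After conjugation it is Bernoulli, necessarily of type
$(2,2)$, and $\Lambda(2,2)=\log2<c$. Such a sequence is not uniformly
Lipschitz, and it cannot be extracted from a meromorphic family.
\end{example}

\end{document}
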